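# Strategic Stability for Nongeneric Finite Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kohlberg and Mertens asked whether strategic stability can be derived from decision-theoretic requirements. For generic extensive-form games, such requirements are known to force the homological stability of Mertens. We determine what the standard requirements imply when genericity is dropped. Firstly, we attach a refinement to every Morava K-theory. Each of them satisfies existence, connectedness, admissibility, backward and forward induction, invariance to embedding, decomposition and best-response robustness. Secondly, we prove that a set of equilibria is robust in all replications of the game exactly when it contains a solution of one of these refinements. Finally, we construct two-player games in which an equilibrium component contains such a solution but no Mertens-stable set. Thus the requirements do not imply Mertens stability, and the Morava K-theories describe exactly what they do imply.

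**Keywords:** Nash equilibrium, Strategic stability, Best-response robustness, Degree theory, Morava K-theory

## 1. Introduction

Refinements of Nash equilibrium discard predictions that do not survive small mistakes by the players. Kohlberg and Mertens [14] proposed to judge a refinement by a list of requirements and, ideally, to derive it from them. Mertens [15, 16, 17] then constructed a refinement that meets the list. His definition is topological, and one would like to know whether the requirements leave any other choice.

Let $G$ be a finite game in which player $k$ has the set $A^k$ of pure strategies. Put $n:=\sum_k|A^k|$, and let $\Sigma\subset\mathbb R^n$ be the set of mixed profiles. We write $F_a(x)$ for the payoff that the pure strategy $a$ gives its owner against $x$. A *tremble* is a vector $\eta\in\mathbb R^n_+$ with $\sum_{a\in A^k}\eta_a<1$ for all $k$. The equilibria of the perturbed game form the set
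$$
E(\eta):=\{x\in\Sigma \mid x\ge\eta,\ \text{and } a \text{ is a best reply to } x \text{ whenever } x_a>\eta_a\}.
$$
We denote by $G_1\times G_2$ the game in which disjoint groups of players play $G_1$ and $G_2$ separately, and by $G^r$ the product of $r$ copies of $G$.

A *refinement* assigns to each finite game a family of nonempty closed subsets of $E(0)$, called solutions. We consider the following requirements.

- **(R1) Existence and connectedness.** Every game has a solution, and solutions are connected.
- **(R2) Admissibility.** Solutions consist of perfect equilibria, so they use no weakly dominated strategy.
- **(R3) Backward induction.** Every solution contains a proper equilibrium. By [21], it therefore induces a quasi-perfect equilibrium in every extensive form of the game.
- **(R4) Iterated dominance and forward induction.** If a pure strategy is weakly dominated, or is an inferior reply throughout a solution $S$, then $S$ contains a solution of the game without that strategy.
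- **(R5) Invariance to embedding.** If $\hat G$ embeds $G$ (Definition 2.2), the solutions of $G$ are exactly the images of the solutions of $\hat G$.
- **(R6) Decomposition.** The product of solutions of $G_1$ and $G_2$ is a solution of $G_1\times G_2$.
- **(R7) Robustness.** Every solution is robust (Definition 2.1).

The problem is whether these requirements force every solution to contain a Mertens-stable set.

The known answers are affirmative and assume genericity. Govindan and Wilson [9] showed that admissibility, backward induction and invariance to embedding suffice for two-player extensive-form games with generic payoffs. In [10], they treated generic extensive-form games with any number of players, using backward induction and two invariance axioms.

For arbitrary games, the closest work is their study of metastability [8]. It derives a homotopy condition from robustness in larger games, at the price of a weaker decomposition property than that of Mertens. Hillas, Jansen, Potters and Vermeulen [12] proved that Mertens-stable sets have the robustness property introduced by Hillas [11]. As far as we know, it has remained open whether a robust set must contain a Mertens-stable set, even when all of (R1)–(R7) are imposed.

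We solve this problem for all finite games. Our contributions are the following.

i) For every Morava K-theory $h$ we define $h$-stable sets and prove that they satisfy (R1)–(R7) (Theorem 3.2). Rational and mod $p$ cohomology, which underlie Mertens's definition, are the extreme members of this family.

ii) A closed set $S$ of equilibria has $S^r$ robust in $G^r$ for all $r$ if and only if it contains an $h$-stable set for some $h$ (Theorem 4.2). Hence the sets that can be selected under (R1)–(R7) are, up to taking supersets, exactly the $h$-stable sets.

iii) For every Morava K-theory $h$ of finite positive height, some two-player game has an equilibrium component that contains an $h$-stable set but no Mertens-stable set (Theorem 5.2). The answer to the problem is therefore negative.

Our use of degree resembles the argument of Diao, Dai and Zhang [6] for robust isolated calmness. There, a nonzero degree of a proximal best-response map keeps an equilibrium alive under small perturbations. The graph of $E$ can have larger dimension than the space of trembles, and an integer degree then loses information. We therefore let the degree take values in a generalized cohomology theory. The other tools are Dold's fixed-point transfer [7] and the nilpotence and periodicity theorems [5, 13]. The idea that extra players supply suspension coordinates comes from [8].

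Section 2 collects definitions and preliminary results. Section 3 verifies the requirements, and Section 4 proves the converse. Section 5 constructs the two-player games, and Section 6 concludes.

## 2. Preliminaries

Distances are measured in the maximum norm. We begin with the two notions used in (R5) and (R7).

**Definition 2.1.** A closed set $S\subset E(0)$ is *robust* if for every neighborhood $V$ of $S$ there is $\varepsilon>0$ such that every continuous $g:\Sigma\to[0,\varepsilon]^n$ admits $x\in V$ with $x\in E(g(x))$.

These are the CKM-sets of [12], where the property is shown to be equivalent to a variant of Hillas's best-response stability. We use only Definition 2.1.

**Definition 2.2** (cf. [9])**.** A game $\hat G$ *embeds* $G$ if the following hold.

i) Its players are those of $G$ (insiders) and possibly others (outsiders). The outsiders' mixed profile is denoted by $y^o$.

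ii) Insider $k$ has pure strategies $A^k\cup D^k$. Each $d\in D^k$ represents a mixture $f_d(y^o)$ over $A^k$ that depends multilinearly on $y^o$.

iii) At every mixed profile $y$, the insiders receive their payoffs in $G$ at
$$f(y):=y_A+\sum_{d}y_d\,f_d(y^o)\in\Sigma .$$

The image of a set of profiles of $\hat G$ is its image under $f$.

This covers both the addition of duplicate strategies [14] and the small worlds axiom [17].

Let $\mathcal M$ be the family of Morava K-theories $K(p,j)$, where $p$ is a prime and $0\le j\le\infty$; see [19]. By convention, $K(p,0)=H(\cdot;\mathbb Q)$ and $K(p,\infty)=H(\cdot;\mathbb F_p)$. For the other values of $j$, the coefficient ring is $\mathbb F_p[v,v^{-1}]$, of period $2(p^j-1)$. Each $h\in\mathcal M$ is a multiplicative cohomology theory over a graded field and satisfies the Künneth formula.

Unless stated otherwise, spaces are locally compact semialgebraic sets. Such a set $Y$ has finitely many components, and its one-point compactification $Y^+$ is a finite complex [3]. For a multiplicative cohomology theory $h$, put
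$$h_c^*(Y):=\tilde h^*(Y^+)=\varinjlim_{C\text{ compact}}h^*(Y,Y\setminus C).$$
If $\psi:Y\to\mathbb R^d$ is continuous and has a compact zero set, let $\deg_h\psi\in h^d_c(Y)$ be the pullback of the canonical generator of $h^d(\mathbb R^d,\mathbb R^d\setminus\{0\})$. The following standard properties are immediate from this definition.

**Lemma 2.3.**

i) If $\psi$ has no zero, then $\deg_h\psi=0$. The degree is invariant under homotopies whose zeros stay in a compact set.

ii) If $\rho$ is proper, for example the inclusion of a closed subset, then $\deg_h(\psi\circ\rho)=\rho^*\deg_h\psi$.

iii) If an open set $O\subset Y$ contains the zeros of $\psi$, then extension by zero sends $\deg_h(\psi|_O)$ to $\deg_h\psi$. The degree is additive over the components of $Y$.

iv) We have $\deg_h(\psi_1\times\psi_2)=\deg_h\psi_1\times\deg_h\psi_2$. For $h\in\mathcal M$, this is nonzero if and only if both factors are nonzero.

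For a proper map $q$ into an open convex set $Q\subset\mathbb R^d$, we write $\deg_hq:=\deg_h(q-q_0)$ for any $q_0\in Q$. This is the pullback under $q^+$ of the generator $\iota$ of the cohomology of the sphere $Q^+$.

Let $\mathcal E:=\{(\eta,x)\mid \eta>0,\ x\in E(\eta)\}$, $\pi(\eta,x):=\eta$ and $U_\varepsilon:=(0,\varepsilon)^n$, where $\varepsilon<1/n$. For a closed set $X\subset\mathcal E$, the map $\pi$ from $X_\varepsilon:=X\cap\pi^{-1}(U_\varepsilon)$ to $U_\varepsilon$ is proper.

**Definition 2.4.** A closed semialgebraic set $X\subset\mathcal E$ is *$h$-essential* if $\deg_h(\pi|_{X_\varepsilon})\ne0$ for some $\varepsilon$. A nonempty closed set $S\subset\Sigma$ is *$h$-stable* if, for every $\delta>0$, some connected $h$-essential set is within Hausdorff distance $\delta$ of $\{0\}\times S$.

By Lemma 2.3 iii), the degree is then nonzero for all smaller $\varepsilon$. For the same reason, the cubes $U_\varepsilon$ may be replaced by any cofinal family of open convex sets. By Lemma 2.3 ii), a closed semialgebraic set containing an $h$-essential set is $h$-essential.

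**Remark 2.5.** A *Mertens-stable set* [15] is a Hausdorff limit of sets $X_0:=\{x\mid(0,x)\in\operatorname{cl}X\}$, where $X\subset\mathcal E$ is closed, semialgebraic and connected near $\eta=0$. The projection $\pi$ is required to be nontrivial in homology relative to the boundary, for some coefficient group. The induced homomorphism is evaluation on the integral degree, so such an $X$ is $H(\cdot;\mathbb Z)$-essential. For ordinary cohomology over a field, Definition 2.4 is Mertens's definition with a slightly weaker connectedness condition.

**Lemma 2.6.** *A closed set $S\subset\Sigma$ contains an $h$-stable set if and only if every neighborhood of $\{0\}\times S$ contains an $h$-essential set.*

*Proof.* Necessity is clear. Conversely, take $h$-essential sets $X^i$ within distance $1/i$ of $\{0\}\times S$. For small $\varepsilon$, some component of $X^i_\varepsilon$ has nonzero degree, and its closure in $\mathcal E$ is connected and $h$-essential. Along a subsequence, these sets converge in Hausdorff distance to $\{0\}\times S'$ for a closed set $S'\subset S$. This set is $h$-stable. ∎

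**Lemma 2.7.** *Let $h\in\mathcal M$, let $B$ be connected, and let $\Gamma:B\times\mathbb R^m\to\mathbb R^m$ be bounded, continuous and semialgebraic. Put $Z:=\{(b,\xi)\mid\xi=\Gamma(b,\xi)\}$, with projection $\rho:Z\to B$. Then $Z$ has a component $Z'$ such that $\rho(Z')=B$ and*
$$\rho^*:h_c^*(B')\to h_c^*\big(Z'\cap\rho^{-1}(B')\big)$$
*is injective for every open semialgebraic $B'\subset B$.*

*Proof.* Each of the finitely many components $Z_i$ is proper over $B$. The Brouwer degree of $\xi-\Gamma(b,\xi)$ around the fiber of $Z_i$ over $b$ is locally constant in $b$, hence a constant $d_i$. Since $\Gamma$ is bounded, $\sum_id_i=1$. Choose $Z'=Z_i$ with $d_i\ne0$ in the field $h^0(\mathrm{pt})$. Then every fiber of $Z'$ is nonempty.

Apply Dold's fixed-point transfer [7] to the pairs $(B',B'\setminus C)$, with $C$ compact. It gives a homomorphism $\mathrm{tr}$ such that $\mathrm{tr}\circ\rho^*$ is multiplication by a class $I\in h^0(B')$ whose restriction to every point is $d_i$. Since $B'$ has the homotopy type of a finite complex, $I-d_i$ is nilpotent. Thus $I$ is invertible and $\rho^*$ is injective. ∎

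Finally, we record two results of stable homotopy theory in the form that we need.

**Theorem 2.8** ([5, 13, 18])**.**

*i) Let $u:W\to S^d$ be a based map from a finite complex, with $u^*\iota=0$ for every $h\in\mathcal M$. Then some suspension of some smash power $u^{\wedge r}$ is null-homotopic.*

*ii) For every prime $p$ and $1\le j<\infty$, there is a map $u:W\to S^d$ from a finite complex, with $d\ge1$, such that $\tilde H^d(W;\mathbb Z)=0$ and $K(p,j)$ is the only $h\in\mathcal M$ for which $u^*\iota\ne0$.*

Part i) is the nilpotence theorem [13, Theorem 3]. That theorem is stated one prime at a time. Here rational vanishing makes the stable class of $u$ torsion, so only finitely many primes matter.

For ii), the periodicity theorem and [18] provide a finite $p$-torsion spectrum $T$ and a self-map $\Sigma^eT\to T$, with $e>0$. This map induces a nonzero isomorphism in $K(p,j)$ and zero in the other theories. Pass to an iterate for which $\Sigma^eT\wedge DT$ has cells only in positive dimensions, where $DT$ is the dual of $T$. By the Künneth formula, the adjoint $\Sigma^eT\wedge DT\to S^0$ is detected by the same theories as the self-map. Let $u$ be a map of complexes representing this adjoint.

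## 3. The requirements satisfied by $h$-stable sets

Throughout this section, $h\in\mathcal M$. The only delicate requirement is (R5), because a stable set must be lifted to a connected set that covers all of it.

**Proposition 3.1.** *If $\hat G$ embeds $G$, the $h$-stable sets of $G$ are exactly the images of the $h$-stable sets of $\hat G$.*

*Proof.* Let $\hat n$ and $n_o$ be the numbers of pure strategies in $\hat G$ and of the outsiders. Write a tremble of $\hat G$ as $\hat\eta=(\hat\eta_A,\hat\eta_D,\hat\eta_o)$, and put $w(\lambda,y^o):=\sum_d\lambda_df_d(y^o)$. For a profile $y\ge\hat\eta$, define
$$
\eta:=\hat\eta_A+w(\hat\eta_D,y^o),\qquad x:=f(y).\tag{3.1}
$$
Then $x-\eta=(y-\hat\eta)_A+w((y-\hat\eta)_D,y^o)$. Moreover, $d$ is a best reply to $y$ exactly when $f_d(y^o)$ is supported on best replies to $x$. Hence the insiders' equilibrium conditions at $(\hat\eta,y)$ are equivalent to $x\in E(\eta)$.

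*Step 1: a change of coordinates.* Given $y^o$, positive trembles $\eta$ and $\hat\eta_o$, and $\lambda\in\mathbb R^D_{++}$, define $\hat\eta=\theta_{y^o}(\eta,\lambda,\hat\eta_o)$ by
$$
\hat\eta_D=\frac{\lambda}{1+\max_aw_a(\lambda,y^o)/\eta_a},\qquad \hat\eta_A=\eta-w(\hat\eta_D,y^o).
$$
The map $\theta_{y^o}$ is a homeomorphism onto the positive trembles of $\hat G$. Its inverse is given by (3.1) and
$$\lambda=\frac{\hat\eta_D}{1-\max_aw_a(\hat\eta_D,y^o)/\eta_a}.$$
Both maps are jointly continuous in their arguments and $y^o$. Therefore $\Psi(\hat\eta,y):=(\eta,x,\lambda,\hat\eta_o)$ is proper on the graph $\hat{\mathcal E}$ of $\hat G$.

Put $\Lambda_\varepsilon:=\mathbb R^D_{++}\times(0,\varepsilon)^{n_o}$. For a closed semialgebraic $\hat X\subset\hat{\mathcal E}$, let
$$O_\varepsilon:=\hat X\cap\Psi^{-1}(\mathcal E_\varepsilon\times\Lambda_\varepsilon),\qquad q:=(\eta,\lambda,\hat\eta_o):O_\varepsilon\to U_\varepsilon\times\Lambda_\varepsilon .$$
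We claim that
$$
\hat X\text{ is }h\text{-essential}\iff \deg_hq\ne0\text{ for all small }\varepsilon.\tag{3.2}
$$
Indeed, $\hat X_{\varepsilon/\hat n}\subset O_\varepsilon\subset\hat X_{n\varepsilon}$. Fix $\hat\eta_0\in(0,\varepsilon/\hat n)^{\hat n}$. On $O_\varepsilon$ we have $\hat\eta-\hat\eta_0=\theta_{y^o}(q)-\hat\eta_0$.

Move the subscript $y^o$ linearly to a fixed profile. At every zero of this homotopy, $q$ belongs to the set of points $\theta_{y'}^{-1}(\hat\eta_0)$, where $y'$ ranges over the outsiders' profiles. This is a compact subset of $U_\varepsilon\times\Lambda_\varepsilon$. A homeomorphism has local degree $\pm1$, so $\deg_h(\hat\eta-\hat\eta_0)=\pm\deg_hq$ on $O_\varepsilon$. Lemma 2.3 iii) now gives (3.2).

*Step 2: images are stable.* Let $\hat X$ be connected, $h$-essential and close to $\{0\}\times\hat S$. Let $X$ be the closure in $\mathcal E$ of its image under (3.1). Then $X$ is connected and close to $\{0\}\times f(\hat S)$. The map $q$ factors through the proper map $\Psi:O_\varepsilon\to X_\varepsilon\times\Lambda_\varepsilon$. Thus $\deg_hq$ is the pullback of
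$$
\deg_h(\pi|_{X_\varepsilon})\times\deg_h(\mathrm{id}_{\Lambda_\varepsilon}).\tag{3.3}
$$
By (3.2), $X$ is $h$-essential. Hence $f(\hat S)$ is $h$-stable whenever $\hat S$ is.

*Step 3: stable sets lift.* Let $X$ be connected, $h$-essential and within a small distance $\delta$ of $\{0\}\times S$. Put $B:=X\times\Lambda_\delta$. For $b=(\eta,x,\lambda,\hat\eta_o)\in B$ and an outsiders' profile $y^o$, define
$$\hat\eta:=\theta_{y^o}(\eta,\lambda,\hat\eta_o),\qquad y_A:=x-\eta+\hat\eta_A,\qquad y_D:=\hat\eta_D .$$
Then $y\ge\hat\eta$ on the insiders' coordinates, $f(y)=x$, and the insiders' equilibrium conditions hold.

The outsiders' conditions say that $y^o$ is a fixed point of the proximal best-response map
$$
y^o\longmapsto\Pi_{\hat\eta_o}\big(y^o+\hat F^o(y)\big).
$$
Here $\hat F^o$ lists their pure-strategy payoffs, and $\Pi_{\hat\eta_o}$ is the Euclidean projection onto their profiles that are $\ge\hat\eta_o$. Extend this map to $\mathbb R^{n_o}$ by first projecting onto their mixed profiles, and take the component $Z'$ given by Lemma 2.7.

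We regard $Z'$ as a subset of $\hat{\mathcal E}$ on which $\Psi$ is the projection to $B$. Its closure $\hat X$ is connected. The pullback of the nonzero class (3.3) to the part of $Z'$ over $X_\varepsilon\times\Lambda_\varepsilon$ is nonzero. This part is closed in $O_\varepsilon$, so $\hat X$ is $h$-essential by (3.2).

All trembles in $\hat X$ are at most $n\delta$. Since $Z'$ covers $B$, the profiles $f(y)$ occurring in $Z'$ are exactly the profiles occurring in $X$. Let $\delta\to0$ and take a Hausdorff limit along a subsequence. We obtain an $h$-stable set $\hat S$ with $f(\hat S)=S$. ∎

The remaining arguments adapt those of [11, 14, 15] to the degree $\deg_h$.

**Theorem 3.2.** *For every $h\in\mathcal M$, the refinement that selects the $h$-stable sets satisfies* (R1)–(R7).

*Proof.* (R1) and (R2). Apply Lemma 2.7 with $B=U_\varepsilon$ to the proximal best-response map of $G$ with trembles $\eta$. It shows that $\mathcal E$ is $h$-essential. By Lemma 2.6, $E(0)$ contains an $h$-stable set. An $h$-stable set is connected because it is a Hausdorff limit of connected sets. Its points are limits of equilibria for positive trembles tending to zero, so they are perfect.

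(R7). Let $S$ be $h$-stable and let $V$ be a closed neighborhood of $S$. Choose $X$ with all its profiles in $V$ and $\deg_h(\pi|_{X_\varepsilon})\ne0$. Let $g:\Sigma\to[0,\varepsilon/2]^n$ be continuous, and let $0<s<\varepsilon/2$. The map $g+s\mathbf 1$ takes values in a compact subset of $U_\varepsilon$. By a linear homotopy, $\eta-g(x)-s\mathbf 1$ has nonzero degree on $X_\varepsilon$, so it has a zero. Letting $s\to0$ gives $x\in V$ with $x\in E(g(x))$.

(R3). For small $\delta>0$, $s>0$ and $a\in A^k$, put
$$
g_a(x):=\delta^{1+\rho_a(x)},\qquad \rho_a(x):=\sum_{a'\in A^k}\min\Big\{1,\max\Big\{0,\frac{F_{a'}(x)-F_a(x)}{s}\Big\}\Big\}.
$$
By (R7), there is $x\in V$ with $x\in E(g(x))$. If $F_{a'}(x)\ge F_a(x)+s$, then $\rho_a(x)\ge\rho_{a'}(x)+1$. Therefore
$$x_a=g_a(x)\le\delta g_{a'}(x)\le\delta x_{a'}.$$
Also $x\ge\delta^{n+1}\mathbf 1$. Letting $s\to0$ gives a $\delta$-proper profile in $V$. Letting $\delta\to0$ and shrinking $V$ gives a proper equilibrium in $S$.

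(R4). Let $a$ be the deleted strategy, and let $X$ be $h$-essential and close to $\{0\}\times S$. Then $a$ is an inferior reply throughout $X$, so $x_a=\eta_a$ there. Write $\eta=(\eta',\eta_a)$, and let $U'_\varepsilon$ be the cube for $\eta'$.

Let $W$ be the closure of $X_\varepsilon$ over $U'_\varepsilon\times[0,\varepsilon)$. The set $X':=W\cap\{\eta_a=0\}$ lies in the graph of the smaller game, and $W\setminus X'=X_\varepsilon$. The connecting homomorphism $h_c^{n-1}(U'_\varepsilon)\to h_c^n(U_\varepsilon)$ is an isomorphism. By naturality, the connecting homomorphism of $(W,X')$ sends $\deg_h(\pi|_{X'})$ to $\pm\deg_h(\pi|_{X_\varepsilon})$. Hence the closure of $X'$ is $h$-essential in the smaller game, and Lemma 2.6 applies.

(R5) is Proposition 3.1. For (R6), a product of connected $h$-essential sets is connected, and it is $h$-essential by Lemma 2.3 iv). ∎

## 4. The robustness of replicated games

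Under (R6) and (R7), every power of a solution is robust. We now show that this property alone produces an $h$-stable set. The first step turns a null-homotopy into a perturbation without coincidences.

**Lemma 4.1.** *Let $q:Y\to\mathbb R^d$ be proper, and suppose that $q^+$ is null-homotopic. Then there is a bounded continuous map $g:Y\times\mathbb R\to\mathbb R^{d+1}$ with $g(y,\tau)\ne(q(y),\tau)$ for all $(y,\tau)$.*

*Proof.* Let $\sigma:\mathbb R^d\to S^d\subset\mathbb R^{d+1}$ be the inverse stereographic projection, with $\sigma(0)=\nu$ and $\sigma(\infty)=-\nu$. There is a homotopy $H_t:Y\to S^d$ from $\sigma\circ q$ to the constant $-\nu$ such that $H^{-1}(\nu)$ is compact. The zeros of the homotopy
$$(y,\tau)\longmapsto \exp(\tau)H_t(y)-\nu$$
stay in a compact set, and there are none at $t=1$.

At $t=0$ this map is $\chi\circ(q\times\mathrm{id})$, where $\chi(\xi,\tau):=\exp(\tau)\sigma(\xi)-\nu$. The only zero of $\chi$ is the origin, and $\chi'(0)$ is invertible. The maps $\chi(s\,\cdot)/s$ join $\chi$ to $\chi'(0)$ without creating zeros.

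After multiplying by $\chi'(0)^{-1}$, we obtain a homotopy $\psi_t$ from $\psi_0=q\times\mathrm{id}$ to a map $\psi_1$ without zeros. All its zeros lie in a compact set $C\subset Y\times\mathbb R$. Choose a compactly supported continuous $\beta:Y\times\mathbb R\to[0,1]$ that equals $1$ on $C$. Then $\psi(z):=\psi_{\beta(z)}(z)$ has no zero and equals $\psi_0$ outside a compact set. Take $g:=\psi_0-\psi$. ∎

**Theorem 4.2.** *Let $S\subset E(0)$ be nonempty and closed. The following are equivalent:*

*i) $S^r$ is robust in $G^r$ for every $r\ge1$;*

*ii) $S$ contains an $h$-stable set for some $h\in\mathcal M$.*

*Proof.* The implication ii) ⟹ i) follows from (R6) and (R7) in Theorem 3.2. Assume i). For a closed semialgebraic neighborhood $V$ of $S$, put $X(V):=\{(\eta,x)\in\mathcal E\mid x\in V\}$.

Fix $V$ and write $X=X(V)$. By Hardt's triviality theorem [3], there is $\varepsilon_0$ such that $X_{\varepsilon_0}$ is a product over $(0,\varepsilon_0)$ with respect to the function $\max_a\eta_a$. For $\varepsilon\le\varepsilon_0$, the collapse maps $X_{\varepsilon_0}^+\to X_\varepsilon^+$ and $U_{\varepsilon_0}^+\to U_\varepsilon^+$ are therefore homotopy equivalences. They commute with $\pi^+$. Thus, up to homotopy equivalence, the map
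$$
\pi^+:X_\varepsilon^+\to U_\varepsilon^+\cong S^n\tag{4.1}
$$
does not depend on $\varepsilon\le\varepsilon_0$.

*Step 1: $X(V)$ is $h$-essential for some $h\in\mathcal M$.* Suppose not. Then $V$ contains no completely mixed equilibrium $x$, for otherwise $X$ would contain $U_\varepsilon\times\{x\}$ for small $\varepsilon$. Consequently, for every uniform tremble $\tau\mathbf 1$ with $\tau>0$,
$$
\xi\in V\cap E(\tau\mathbf 1)\ \Longrightarrow\ \min_a\xi_a=\tau.\tag{4.2}
$$
Indeed, if all coordinates exceeded $\tau$, all strategies would be best replies. So a copy of $G$ can store a number that is chosen by the perturbation and can be read from the profile.

By Theorem 2.8 i), there are $r$ and $l$ such that the $l$-fold suspension of the $r$-th smash power of (4.1) is null-homotopic. The same $r$ and $l$ work for all $\varepsilon\le\varepsilon_0$. Put
$$d:=nr+l+1,\qquad Q:=(0,\varepsilon)^d,\qquad Y:=X_\varepsilon^r\times(0,\varepsilon)^{l+1}.$$
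We regard $Y$ as a closed subset of $Q\times\Sigma^r$, with the trembles as the first $nr$ coordinates of $Q$.

Identify $(0,\varepsilon)$ with $\mathbb R$ and apply Lemma 4.1. We obtain a cube $Q_0=[\kappa,\varepsilon-\kappa]^d$, with $\kappa>0$, and a continuous $g:Y\to Q_0$ such that
$$
g(\mu,x)\ne\mu\quad\text{for all }(\mu,x)\in Y.\tag{4.3}
$$
By Tietze's theorem, $g$ extends to a map $Q\times\Sigma^r\to Q_0$.

Write a profile of $G^{r+d}$ as $(x,\xi^1,\dots,\xi^d)$, with $x\in\Sigma^r$. Let $\mu\in Q_0$ have the entries $\min_a\xi^i_a$, truncated to $[\kappa,\varepsilon-\kappa]$. Define a continuous profile-dependent tremble as follows.

- The first $r$ copies of $G$ receive the first $nr$ entries of $\mu$.
- The copy with profile $\xi^i$ receives the uniform tremble $g_i(\mu,x)\mathbf 1$.

All these trembles are smaller than $\varepsilon$.

Suppose that a profile in $V^{r+d}$ is an equilibrium for the tremble that it determines. The conditions for the first $r$ copies give $(\mu,x)\in Y$. Those for the other copies give $\mu=g(\mu,x)$ by (4.2). This contradicts (4.3). Since $r$ and $d$ do not depend on $\varepsilon$, the set $S^{r+d}$ is not robust, contrary to i).

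*Step 2: one theory works for all $V$.* Take neighborhoods $V_1\supset V_2\supset\cdots$ with intersection $S$. Choose $h_i$ such that $X(V_i)$ is $h_i$-essential. Then $X(V_i)$ is $h_{i'}$-essential for all $i'\ge i$. If some theory occurs infinitely often, it works for every $V_i$.

Otherwise, pass to a subsequence of distinct theories $h_i=K(p_i,j_i)$ with $j_i\ge1$, along which $p_i$ is constant or tends to infinity. Their periods tend to infinity, where the period for $j_i=\infty$ is taken to be infinite.

Fix $i$. Once the period of $h_{i'}$ exceeds $n$ and the dimension of the complex in (4.1), the Atiyah–Hirzebruch spectral sequence identifies $h_{i'}^n$ naturally with $H^n(\cdot;\mathbb F_{p_{i'}})$ on both spaces in (4.1). Thus the integral degree for $X(V_i)$ is nonzero modulo $p_{i'}$ for all large $i'$.

If the primes are equal to $p$, then $H(\cdot;\mathbb F_p)$ works for every $V_i$. If they tend to infinity, the integral degree is not torsion, and $H(\cdot;\mathbb Q)$ works. In every case Lemma 2.6 gives ii). ∎

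Combining Theorems 3.2 and 4.2 determines the content of the requirements in every finite game.

**Corollary 4.3.** *For a closed set $S\subset E(0)$, the following are equivalent:*

*i) $S$ contains a solution of some refinement satisfying* (R1)–(R7)*;*

*ii) $S$ contains a solution of some refinement satisfying* (R6) *and* (R7)*;*

*iii) $S$ contains an $h$-stable set for some $h\in\mathcal M$.*

## 5. Games with two players

It remains to show that the theories $K(p,j)$ with $1\le j<\infty$ select something new. We realize an arbitrary map into a sphere as the projection $\pi$ near one equilibrium component. For the realization of complexes as components, without regard to trembles, see Balkenborg and Vermeulen [2].

Let $u:W\to S^{m-1}$ be a map from a nonempty finite complex, with $m\ge2$. By simplicial approximation, we may assume that $u$ is a simplicial map to the boundary of the standard simplex $\Delta^m\subset\mathbb R^{m+1}$.

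Let $L$ be the simplicial cone over $W$, with vertex set $I$ and $M:=|I|$. Define a linear map $\phi:\mathbb R^I\to\mathbb R^{m+1}$ by sending the vertices of $W$ to their images under $u$, and the apex to the barycenter of $\Delta^m$. Put
$$\operatorname{cone}L:=\{z\in\mathbb R^I_+\mid \operatorname{supp}z\subset\sigma\text{ for some face }\sigma\in L\}.$$

Player 1 chooses a pair $(\alpha,c)$, where $\alpha\in I\sqcup\{*\}\sqcup\{0,\dots,m\}$ and $c\in\{0,1\}$. Player 2 chooses a pair $(\beta,c')$, where $\beta\in L\sqcup J$ and $c'\in\{0,1\}$. The set $J$ consists of $M+2(m+1)$ actions, called objections. For a mixed profile, write
$$
\begin{gathered}
z_v:=\Pr(\alpha=v)-\tfrac1{2M}\quad(v\in I),\qquad t_i:=\Pr(\alpha=i)\quad(0\le i\le m),\\
\gamma:=\Pr(c=1),\qquad\gamma':=\Pr(c'=1),\qquad\omega:=\Pr(\beta\in J).
\end{gathered}
$$
Each player receives the sum of the payoffs of the two entries of the chosen pair:

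| Player | Choice | Payoff |
|---|---|---|
| 1 | $\alpha\in I\sqcup\{*\}$ | $0$ |
| 1 | $\alpha\in\{0,\dots,m\}$ | $-1$ |
| 1 | $c$ | $c\,(\gamma'-\omega-\frac12)$ |
| 2 | $\beta=\sigma\in L$ | $-\sum_{v\notin\sigma}z_v$ |
| 2 | one objection for each $v\in I$ | $-2Mz_v$ |
| 2 | two objections for each $i$ | $\pm(t_i-\phi_i(z))$ |
| 2 | $c'$ | $c'(\gamma-\frac12)$ |

Every payoff is affine in the opponent's mixed strategy, so the table defines a bimatrix game $G_u$. Let $C$ be its set of equilibria with $\gamma\ge\frac12$, and put $X:=\{(\eta,x)\in\mathcal E\mid\gamma\ge\frac12\}$.

**Proposition 5.1.** *The set $C$ is a component of the equilibria of $G_u$. Every point of $\mathcal E$ sufficiently close to $\{0\}\times C$ belongs to $X$. For every multiplicative cohomology theory $h$, the set $X$ is $h$-essential if and only if $u^*\iota\ne0$ in $\tilde h^{m-1}(W)$.*

*Proof.* Let $\eta\ge0$ be small and let $x\in E(\eta)$. We call $x-\eta$ the free mass.

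If $\gamma<\frac12$, then $c'=1$ receives no free mass. Hence $c=1$ is an inferior choice and receives none either. Thus either $\gamma\ge\frac12$ or $\gamma\le\sum_a\eta_a$. This proves the second assertion and separates $C$ from the other equilibria.

The actions $0,\dots,m$ are inferior, so $t_i=t_i(\eta):=\eta_{(i,0)}+\eta_{(i,1)}$. We claim that some face of $L$ is an optimal choice of $\beta$ if and only if
$$
z\in\operatorname{cone}L\quad\text{and}\quad\phi(z)=t(\eta).\tag{5.1}
$$
If $\zeta:=\max_v(-z_v)>0$, every face earns at most $M\zeta$, whereas some objection earns $2M\zeta$. If $z\ge0$, the faces earn at most $0$, and the best objection earns $\|t-\phi(z)\|$. The claim follows. Under (5.1), the objections with payoffs $\pm(t_i-\phi_i(z))$ are optimal as well.

Now suppose that $\gamma\ge\frac12$. Then $c=1$ receives free mass, so $\omega\le\gamma'-\frac12\le\frac12$. Some face therefore receives free mass, and (5.1) holds.

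Conversely, fix $(\eta,z)$ satisfying (5.1). Since $\sum_vz_v=\sum_it_i$ is small, the prescribed distribution of $\alpha$ is compatible with $\eta$. Let $P$ be the polytope of profiles $x\ge\eta$ that have this distribution of $\alpha$ and put player 2's free mass on optimal choices of $\beta$. On $P$, the numbers $\gamma,\gamma',\omega$ vary independently in intervals whose endpoints are close to $0$ and $1$. Let $\bar\gamma$ and $\bar\gamma'$ be the largest values of $\gamma$ and $\gamma'$.

The equilibria in $P$ with $\gamma\ge\frac12$ form the union of three polytopes:
$$
\begin{aligned}
P_1&:\quad \gamma=\tfrac12,\quad \omega=\gamma'-\tfrac12;\\
P_2&:\quad \gamma\ge\tfrac12,\quad \gamma'=\bar\gamma',\quad \omega=\bar\gamma'-\tfrac12;\\
P_3&:\quad \gamma=\bar\gamma,\quad \gamma'=\bar\gamma',\quad \omega\le\bar\gamma'-\tfrac12 .
\end{aligned}
$$
The polytope $P_2$ meets both of the others, and $P_1\cap P_3=\emptyset$. Their union is therefore contractible. For $\eta=0$, condition (5.1) forces $z=0$, and the union is $C$. Hence $C$ is a component.

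To compute the degree, replace the cubes by the cofinal convex sets
$$U:=\Big\{\eta>0\ \Big|\ \sum_it_i(\eta)<\varepsilon,\ \text{and all coordinates not occurring in } t(\eta) \text{ are less than }\varepsilon\Big\}.$$
Let $Y$ be the set of pairs $(\eta,z)$ with $\eta\in U$ that satisfy (5.1). We have shown that $X\cap\pi^{-1}(U)\to Y$ is a proper surjection with contractible fibers. By the Vietoris–Begle theorem [20], the induced map of one-point compactifications is an isomorphism in integral cohomology. These spaces are finite complexes, so the map is a stable homotopy equivalence. It therefore induces an isomorphism on $h_c^*$.

Use the following coordinates on $U$: the direction $t/\sum_it_i$, the sum $\sum_it_i$, the ratios $\eta_{(i,1)}/t_i$, and the remaining entries of $\eta$. They identify $U$ with $\operatorname{ri}\Delta^m\times Q$, where $Q$ is an open box. They identify $Y$ with $(|L|\setminus|W|)\times Q$, and the projection $Y\to U$ with $\phi\times\mathrm{id}$.

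The one-point compactification of $\phi:|L|\setminus|W|\to\operatorname{ri}\Delta^m$ is the suspension of $u$. Hence the degree is an iterated suspension of $\pm u^*\iota$, which proves the last assertion. ∎

**Theorem 5.2.** *Let $p$ be a prime and $1\le j<\infty$. There is a two-player game with an equilibrium component $C$ such that:*

*i) $C$ contains a $K(p,j)$-stable set;*

*ii) $C$ contains no $h$-stable set for any other $h\in\mathcal M$;*

*iii) $C$ contains no Mertens-stable set, for any coefficient group.*

*Proof.* Take $u$ from Theorem 2.8 ii), and consider $G_u$. By Proposition 5.1 and Lemma 2.6, $C$ contains an $h$-stable set if and only if $u^*\iota\ne0$ in $h$. This proves i) and ii).

Suppose that $C$ contains a Mertens-stable set. By Remark 2.5, there is an $H(\cdot;\mathbb Z)$-essential set $X'$ whose limit set $X'_0$ is close to $C$. The set $X'_0$ consists of equilibria, so it lies in $C$. Then $X'_\varepsilon\subset X_\varepsilon$ for small $\varepsilon$, and $X$ is $H(\cdot;\mathbb Z)$-essential. This contradicts Proposition 5.1, since $\tilde H^{m-1}(W;\mathbb Z)=0$. ∎

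**Corollary 5.3.** *There is a refinement satisfying* (R1)–(R7) *that, in some two-player game, selects a set containing no Mertens-stable set. In particular, a robust set need not contain a Mertens-stable set, and the axioms of* [9] *do not imply Mertens stability without genericity.*

**Remark 5.4.** For Theorem 5.2 i) and iii), and hence for Corollary 5.3, a classical map suffices. Let $T=S^{2e-1}\cup_3D^{2e}$, with $e$ large. Adams [1] constructed a map $\Sigma^4T\to T$ that is an isomorphism in complex K-theory. Its composite with the collapse $T\to S^{2e}$ is detected by $K(3,1)$, while $\tilde H^{2e}(\Sigma^4T;\mathbb Z)=0$.

**Remark 5.5.** By Theorem 5.2 ii), no theory of finite positive height can be omitted from Corollary 4.3. By Theorem 5.2 iii) and [4], the components constructed here have index zero.

## 6. Conclusions

We have determined, for all finite games, which sets of equilibria are compatible with (R1)–(R7). Each Morava K-theory gives a refinement satisfying these requirements. Conversely, decomposition and robustness force every solution to contain a stable set for one of these theories. The theories of finite positive height select components that Mertens's definition rejects, already with two players.

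Several questions remain. We have not treated Mertens's player-splitting property, and we make no claim about the differently formulated axioms of [10]. It would be useful to know whether backward induction, together with a natural invariance axiom, can replace robustness in Corollary 4.3. Finally, our games are large, and we do not know the smallest game in which a robust component contains no Mertens-stable set.
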